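\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{conv}[equation]{Convention}
\theoremstyle{remark}
\newtheorem{examp}[equation]{Example}
\newtheorem{rem}[equation]{Remark}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\dd}{\mathscr D}
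\newcommand{\eu}{\mathsf{eu}}
\newcommand{\M}{\mathsf M}
\newcommand{\J}{\mathsf J}
\newcommand{\G}{\mathsf G}
\newcommand{\vi}{\textup{\textsf{(i)}}\ }
\newcommand{\vii}{\textup{\textsf{(ii)}}\ }
\newcommand{\viii}{\textup{\textsf{(iii)}}\ }

\begin{document}
\title{Purity of nearby cycles for rational Cherednik algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a simple module in category $\OO$ for the rational Cherednik algebra of an arbitrary complex reflection group, at a real parameter. We prove that the monodromy filtration on the specialization of $L$ along any stratum, and on its Bezrukavnikov--Etingof restriction, has semisimple layers. This is the analogue of Gabber's purity theorem. As a consequence, the Loewy length of the restriction is $2d-1$, where $d$ is the size of the largest Jordan block of the Euler element.

No geometric model of category $\OO$ is used. We equip $L$ itself with a Hodge structure, and show that its asymptotics in large degree define a nilpotent orbit on the restriction.
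\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

\subsection{}
The nearby cycles of a simple perverse sheaf need not be semisimple. Gabber's theorem, see \cite[\S5]{BB}, says that for a pure sheaf the monodromy is the only obstruction: the layers of the monodromy filtration are pure, hence semisimple. The same is true of Hodge modules \cite{Sa} and of all semisimple regular holonomic $\dd$-modules \cite{Mo}.

Bellamy and Ginzburg \cite[\S8]{BG} constructed nearby cycles for Cherednik algebras, in the form of a specialization functor. On category $\OO$ they identified it with the restriction functor of \cite{BE}. For the symmetric group, Hamiltonian reduction gave them access to Saito's theory. They deduced that the restriction of a simple module is semisimple exactly when the Euler element acts semisimply on it \cite[\S10.5]{BG}.

Specialization is defined for every complex reflection group, but in general no such Hamiltonian reduction is known. In this paper we prove the purity theorem for all complex reflection groups, by carrying out the Hodge theory directly on the modules.

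\subsection{}\label{notation}
We fix some notation. Let $W$ be a finite unitary reflection group acting on $\h$, with set of reflections $S$. For $s\in S$, let $\alpha_s\in\h^*$ and $\alpha_s^\vee\in\h$ be a root and a coroot with $\alpha_s(\alpha^\vee_s)=2$, and write $s\alpha_s=\lambda_s\alpha_s$. Let $y_i$ be an orthonormal basis of $\h$, and $x_i$ the dual basis. Given a class function $c:S\to\C$, the rational Cherednik algebra $H_c(W,\h)$ is generated by $W$, $\C[x_i]$ and $\C[y_i]$, with
\[
[y_i,x_j]=\kappa_{ij}:=\delta_{ij}-\sum_{s\in S}c_s\,\alpha_s(y_i)\,x_j(\alpha_s^\vee)\,s .
\]
Its Euler element is
\[
\eu=\sum_i x_iy_i+z,\qquad z=-\sum_{s\in S}\frac{2c_s}{1-\lambda_s}\,s .
\]
Category $\OO$ consists of the finitely generated modules on which $\h$ acts locally nilpotently \cite{GGOR}. The generalized eigenspaces of $\eu$ on such a module are finite dimensional; we call them \emph{weight spaces}.

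\begin{conv}
The parameter $c$ is \emph{real}, that is, $c_{s^{-1}}=\overline{c_s}$. Equivalently, the parameters of the Hecke algebra lie on the unit circle.
\end{conv}

There is then an antilinear anti-involution $\dagger$ with $x_i^\dagger=y_i$ and $w^\dagger=w^{-1}$. A Hermitian form $Q$ on a module is \emph{contravariant} if $Q(gu,v)=Q(u,g^\dagger v)$ for all $g\in H_c(W,\h)$. Every simple object of $\OO$ has a nondegenerate contravariant form \cite{ES}. It is usually indefinite.

\subsection{Purity}
Let $W'\subset W$ be a parabolic subgroup, let $Y\subset\h$ be the set of points with stabilizer $W'$, and put $\h'=(\h^{W'})^\perp$. The specialization $\Sp_Y L$ of $L\in\OO$ is a module over $\dd_Y\otimes H_c(W',\h')$. It is also equivariant for a finite group, which does not affect semisimplicity. Its fiber at $b\in Y$ is the restriction $\Res_bL$.

The nilpotent part $N$ of the Euler element of $H_c(W',\h')$ is an endomorphism of both modules. The \emph{monodromy filtration} is the unique finite increasing filtration $\M$ such that $N\M_m\subset\M_{m-2}$ and $N^m:\gr^\M_m\to\gr^\M_{-m}$ is bijective for all $m\ge0$. The main result of the paper reads as follows.

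\begin{thm}\label{main}
Let $L\in\OO$ be simple. For every parabolic subgroup $W'$ and every $m\in\Z$, the following holds.

\vi The module $\gr^\M_m\Res_bL$ is semisimple.

\vii The module $\gr^\M_m\Sp_YL$ is semisimple. It is a direct sum of modules $\mathbb V\otimes L'$, where $L'$ is simple and $\mathbb V$ is an irreducible local system on $Y$. On a dense Zariski open subset of $Y$, each $\mathbb V$ underlies a polarized complex variation of Hodge structure.
\end{thm}

\begin{cor}\label{loewy}
Suppose that $\Res_bL\ne0$, and let $d$ be the size of the largest Jordan block of the Euler element on it. Then $\Res_bL$ has Loewy length $2d-1$. Each of $\Res_bL$ and $\Sp_YL$ is semisimple if and only if $d=1$.
\end{cor}

\begin{examp}
Take $W=S_3$, $W'=S_2$ and $c=1/2$, and let $L$ have the reflection representation as its lowest weight. Then $\Res_bL$ is the projective cover of $L(\mathrm{sgn})$. It is uniserial, with layers $L(\mathrm{sgn})$, $L(\mathrm{triv})$, $L(\mathrm{sgn})$ in weights $1,0,-1$.
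\end{examp}

\begin{rem}
Real parameters include all rational ones, where the Hecke parameters are roots of unity. If $W$ has a single class of reflections, then part (i) holds for every $c\in\C$, since category $\OO$ for $W'$ is semisimple when $c$ is not real. We do not treat general non-real parameters, nor trigonometric Cherednik algebras.
\end{rem}

\subsection{Hodge structures}
The starting point of the proof is the following structure on $L$.

\begin{defn}
A \emph{Hodge module} is an object $M\in\OO$ on which $\eu$ is semisimple, together with a contravariant form $Q$ and a $Q$-orthogonal decomposition $M=\bigoplus_{p\in\Z}M^p$, stable under $W$ and $\eu$, such that
\[
(-1)^pQ\ \text{ is positive definite on }M^p,\qquad x_iM^p\subset M^p\oplus M^{p-1}.
\]
\end{defn}

\begin{prop}\label{hodge}
\vi Every Hodge module is semisimple.

\vii Every simple object of $\OO$ has the structure of a Hodge module.
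\end{prop}

This is a matter of linear algebra. The real problem is to carry the structure through the restriction functor, which is defined by completion at $b$ and ignores the form $Q$.

We say that a Hermitian form $Q$ on a finite dimensional space $A$ \emph{polarizes} a decreasing filtration $\G$ if $A$ is the direct sum of the spaces $A^p=\G^p\cap(\G^{p+1})^\perp$, and $(-1)^pQ$ is positive definite on $A^p$. In \S\ref{whit} we realize the contragredient of $\Res_bL$, tensored with a polynomial ring, as a module $V$ of Whittaker vectors. Write $x'_j,y_j$ for the generators acting on $V$.

\begin{thm}\label{limit}
The module $V$ has a contravariant form $Q_\infty$ and a finite filtration $\G$ by graded, $W'$-stable subspaces, with $y_j\G^p\subset\G^p$ and $x_j'\G^p\subset\G^{p-1}$. On each weight space, the form $Q_\infty(e^{\tau N}\cdot,\cdot)$ polarizes $\G$ for all $\tau\gg0$.
\end{thm}

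Thus each weight space is a nilpotent orbit, and Schmid's theorem \cite{Sch} turns the layers of the monodromy filtration into Hodge modules.

A Whittaker vector $u$ has a component $u_k$ in each graded piece $L_k$. We prove Theorem \ref{limit} by letting $k\to\infty$, with $\log k$ in the role of $\tau$. A resolvent estimate and an index computation show that the vectors $u_k$ account for all the low eigenvectors of a transversal Euler operator. A monotonicity formula then shows that they asymptotically span a Hodge substructure of $L_k$. Finally, a contraction argument replaces the approximate Hodge filtration by an exact one.

\subsection{Related work}
In type $A$, Saito's Hodge modules have also been applied to Cherednik algebras in \cite{Ma,BHM}. For $G(\ell,1,n)$, category $\OO$ has a Lie-theoretic model \cite{RSVV}. For general $W$ one can apply \cite{Mo} to the KZ local system, but this sees only the composition factors of full support. For Coxeter groups, Shelley-Abrahamson \cite{Sh} compared the contravariant form with a flat form on that local system. Whittaker vectors appear in \cite{BE}, and Losev \cite{Lo} proved that they compute the restriction functor.

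The sign rule in our definition of a Hodge module is modeled on the conjecture of Schmid and Vilonen \cite{SV} for real groups. The argument of \S\ref{exist} imitates the Siu--Sampson formula for harmonic maps, and that of \S\ref{bounded} imitates Simpson's estimate for the Higgs field \cite{Si}. The homotopy in \S\ref{index} goes back to Dunkl and Opdam \cite{DO}.

\subsection{Outline of the article}
Section \ref{s2} contains the proof of Proposition \ref{hodge} and a bound on the Higgs field. Whittaker vectors are introduced in section \ref{s3} and compared with the transversal Euler operator in section \ref{s4}. Their asymptotics are studied in section \ref{s5}. The main results are proved in section \ref{s6}.

\section{Hodge modules in category $\OO$}\label{s2}

In this section we prove Proposition \ref{hodge}, and show that the component of $x_i$ of Hodge degree $-1$ is a bounded operator.

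\subsection{}
Let $M$ be a Hodge module. Let $D$ act by $p$ on $M^p$, and put $\J=(-1)^D$. The form $(u,v)=Q(\J u,v)$ is positive definite. Adjoints, norms and orthogonal projections will always refer to it. We write $\|\cdot\|_2$ for the Hilbert--Schmidt norm, and $P^\perp=1-P$ for an orthogonal projection $P$.

By definition,
\[
x_i=a_i+\theta_i,\qquad y_i=a_i^*-\theta_i^*,
\]
where $a_i$ has Hodge degree $0$ and $\theta_i$ has Hodge degree $-1$. Separating degrees in the formulas for $[y_i,x_j]$ and $\eu$ gives
\begin{gather}
[a_i^*,\theta_j]=0,\qquad [a_i^*,a_j]=\kappa_{ij}+[\theta_i^*,\theta_j],\label{rel1}\\
\sum_i\theta_ia_i^*=0,\qquad \sum_i(a_ia_i^*-\theta_i\theta_i^*)=\eu-z.\label{rel2}
\end{gather}

\begin{lem}\label{squares}
Let $P$ and $P_-$ be orthogonal projections in the weight spaces $M_\sigma$ and $M_{\sigma-1}$. For each $i$,
\begin{multline*}
4\re\Tr(P\theta_ia_i^*)-4\re\Tr(P_-\theta_ia_i^*)\\
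=\|P_-^\perp x_i^*P\|_2^2+\|P^\perp y_i^*P_-\|_2^2-\|P^\perp x_iP_-\|_2^2-\|P_-^\perp y_iP\|_2^2 .
\end{multline*}
\end{lem}

\begin{proof}
Drop the index $i$. By \eqref{rel1}, we have $xx^*-y^*y=2(\theta a^*+a\theta^*)=x^*x-yy^*$. So the left hand side equals $\|x^*P\|_2^2-\|yP\|_2^2-\|xP_-\|_2^2+\|y^*P_-\|_2^2$. Split each term using $P$ or $P_-$. The contributions of $PxP_-$ and $P_-yP$ cancel.
\end{proof}

\begin{proof}[Proof of Proposition \ref{hodge}(i)]
Apply the lemma to the projections onto the weight spaces of a submodule $M'$, and sum over $i$. The left hand side vanishes by \eqref{rel2}. The last two terms vanish because $M'$ is a submodule. Hence $M'$ is stable under all $x_i^*$ and $y_i^*$, and its orthogonal complement is a submodule.
\end{proof}

\subsection{Proof of Proposition \ref{hodge}(ii)}\label{exist}
Write $L=\bigoplus_{k\ge0}L_k$, where $\eu$ acts on $L_k$ by $k+h$ with $h\in\mathbb R$. Normalize $Q$ to be positive on $L_0$, and place $L_0$ in Hodge degree $0$. Suppose that the decomposition has been constructed on $L_0,\dots,L_k$. In particular, $\sum_ia_i\theta_i^*=0$ on $L_k$.

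The space $A=\h^*\otimes L_k$ inherits the grading and both forms. Let $x:A\to L_{k+1}$ be the multiplication map, and $y$ its $Q$-adjoint. The $W$-equivariant operator $T=yx$ has matrix entries $T_{ij}=\kappa_{ij}+x_jy_i$. We have $Q(xu,xv)=Q(Tu,v)$. As $x$ is onto, it follows that $\ker T=\ker x$. By induction, the decomposition of $T$ by Hodge degree is
\[
T=T_1+T_0-T_1^*,\qquad T_0^*=T_0,\qquad (T_1)_{ij}=-a_j\theta_i^* .
\]
On an isotypic component for $W$, the operator $xy=\eu-z$ is a real scalar $e$. So $T^2=eT$, which gives
\[
T_1^2=0,\qquad T_0T_1+T_1T_0=eT_1,\qquad T_0^2-eT_0=T_1T_1^*+T_1^*T_1 .
\]
Hence $T_0$ preserves the orthogonal decomposition $\im T_1^*\oplus\im T_1\oplus(\ker T_1\cap\ker T_1^*)$. Diagonalize $T_0$ on the first and third summands. This splits $A$ into orthogonal $T$-stable blocks, with orthonormal bases of two kinds.
\begin{enumerate}
\item One vector $u\in A^p$, with $Tu=0$ or $Tu=eu$.
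\item Two vectors $u\in A^p$ and $u'\in A^{p+1}$, with $Tu=tu+ru'$ and $Tu'=-ru+(e-t)u'$, where $r^2=t(t-e)>0$.
\end{enumerate}

On each block $T$ has rank at most one. The nonzero images of the blocks under $x$ are therefore $Q$-orthogonal lines, and they span $L_{k+1}$. In case (1) with $Tu\neq0$, we have $Q(xu,xu)=(-1)^pe$. We give this line degree $p$ if $e>0$, and degree $p-1$ if $e<0$. In case (2), we have $Q(xu,xu)=(-1)^pt$. We give this line degree $p$ if $t>0$, and degree $p+1$ if $t<0$. Call the last kind of block \emph{bad}.

This defines a $W$-stable decomposition of $L_{k+1}$ with the required signs. We have $x=a+\theta+\psi$ and $y=a^*-\theta^*-\psi^*$, where $\psi$ has degree $+1$ and is supported on the bad blocks. It remains to show that there are no bad blocks.

Each basis vector is killed by two of the maps $a,\theta,\psi$. So $a\theta^*=0$ on $L_{k+1}$. Since $T_1=a^*\psi-\theta^*a$, we get
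\[
\|a^*\psi\|_2^2=\Tr(\psi^*aT_1)=-\sum_{i,j}\Tr(\psi_j^*a_ia_j\theta_i^*).
\]
The degree zero part of $[x_i,x_j]=0$ on $L_{k-1}$ reads $a_ia_j=a_ja_i+\psi_j\theta_i-\psi_i\theta_j$. Substitute this, and use $\sum_ia_i\theta_i^*=0$ on $L_k$. The result is
\[
\|a^*\psi\|_2^2=-\frac12\sum_{i,j}\|\psi_j\theta_i-\psi_i\theta_j\|_2^2 .
\]
Thus $a^*\psi=0$. But a bad block has $(a^*\psi u,u')=(xu,xu')\ne0$. This completes the induction. \qed

\subsection{A bound on the Higgs field}\label{bounded}
From now on $L$ is a simple Hodge module.

\begin{prop}\label{higgs}
Only finitely many $L^p$ are nonzero, and the operators $\theta_i$ are bounded on $L$.
\end{prop}

\begin{proof}
By \eqref{rel2}, the operator $\sum a_ia_i^*$ is positive definite on $L_k$ for large $k$. Then $L_k=\sum a_iL_{k-1}$, which proves the first claim.

Both $\sum(a_ia_i^*-\theta_i\theta_i^*)$ and $\sum(a_i^*a_i-\theta_i^*\theta_i)$ equal $k+O(1)$ on $L_k$. By the first identity, a bound $O(\sqrt k)$ for the $\theta_i$ on $L^{p+1}$ gives such a bound for the $a_i$ on $L^p$. By the second, this gives one for the $\theta_i$ on $L^p$. By descending induction on $p$, all $a_i$ and $\theta_i$ are $O(\sqrt k)$ on $L_k$.

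Now fix $i$ and drop it from the notation. Put $g_p=B-p^2$, with $B$ so large that $g_p$ and $g_{p\pm1}$ are positive whenever $L^p\neq0$. For $m\ge 3B$, let
\[
\Lambda=\max_{p,k}\ \frac{\|\theta|_{L^p_k}\|^2}{g_p\,(k+m)^2}.
\]
We may assume $\Lambda>0$. Take $(p,k)$ attaining the maximum, and unit vectors $v\in L_k^p$, $w\in L_{k+1}^{p-1}$ with
\[
\theta v=\rho w,\qquad\theta^*w=\rho v,\qquad \rho^2=\Lambda g_p(k+m)^2 .
\]
By \eqref{rel1}, we have $\rho a^*w=\theta a^*v$ and $\rho av=\theta^*aw$. The definition of $\Lambda$ therefore gives
\[
\|a^*w\|\le\|a^*v\|,\qquad \|av\|^2\le\Bigl(1+\frac3{k+m}\Bigr)\|aw\|^2\le\|aw\|^2+C,
\]
with $C$ independent of $m$. So $([a^*,a]v,v)\le([a^*,a]w,w)+C$. By \eqref{rel1} again,
\[
2\rho^2\le\|\theta^*v\|^2+\|\theta w\|^2+C'\le\Lambda(k+m)^2\bigl(g_{p+1}+g_{p-1}+3B/m\bigr)+C' .
\]
As $2g_p-g_{p+1}-g_{p-1}=2$, we conclude that $\Lambda m^2\le C'$. Hence $\|\theta|_{L_l}\|^2\le C'B(1+l/m)^2$ for every $l$. Let $m\to\infty$.
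\end{proof}

\section{Whittaker vectors}\label{s3}

In this section we place the restriction of $L$ inside the spaces $L_k$.

\subsection{}\label{whit}
Adding trivial summands to $\h$ multiplies $Y$ by an affine space and replaces $\Sp_YL$ by its pull-back. So we may assume that $\dim Y\ge2$. Up to isomorphism, $\Res_bL$ is independent of $b\in Y$. We choose $b$ to be a unit vector which is not proportional to any coroot.

Put $\n=b^\perp$, $H'=H_c(W',\n)$ and $S''=S\smallsetminus W'$. For $s\in S''$ we have $\alpha_s^\vee\notin\n$ and $s\n\ne\n$. Take $y_0=b$, and let $y_1,\dots,y_r$ be an orthonormal basis of $\n$. \emph{From now on, $i$ runs over $0,\dots,r$, while $j$ and $l$, as indices of generators, run over $1,\dots,r$.} We write $z=z'+z''$ and $\kappa_{jl}=\kappa'_{jl}+\kappa''_{jl}$, where the double primes collect the terms with $s\in S''$.

We recall the construction of \cite[\S3]{BE}. Let $\widehat L_b$ be the completion of the $\C[\h]$-module $L$ at $b$. For $y\in\h$, the formula
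\begin{equation}\label{yprime}
y'f=yf-\sum_{s\in S''}\frac{2c_s}{1-\lambda_s}\frac{\alpha_s(y)}{\alpha_s}\,sf,\qquad f\in L,
\end{equation}
extends to a continuous operator on $\widehat L_b$. These operators, the group $W'$ and the functions $x_i-x_i(b)$ define an action of $H_c(W',\h)$. The resulting module is the completion of $\Res_bL\otimes\C[\h^{W'}]$. The operators in \cite{BE} differ from \eqref{yprime} by conjugation with $\prod_{s\in S''}\alpha_s^{2c_s/(1-\lambda_s)}$. This does not change $\Res_bL$, and it twists $\Sp_YL$ by a unitary local system of rank one, so we ignore it.

The form $Q$ identifies $\prod_kL_k$ with the antidual of $L$. Define
\[
V=\Bigl\{u=(u_k)\in\prod\nolimits_kL_k\ \Big|\ y_0u=u,\ \text{ and each $y_j$ acts nilpotently on $u$}\Bigr\}.
\]
This is the continuous antidual of $\widehat L_b/(x_0-1)\widehat L_b$. So $V$ lies in category $\OO$ for $H'$, and is contragredient to $\Res_bL\otimes\C[\n^{W'}]$. The group $W'$ and the $y_j$ act in the obvious way. Dualizing \eqref{yprime}, we see that the other generators act by
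\begin{equation}\label{xprime}
x_j'u=x_ju-\sum_{s\in S''}g_{j,s}\,s\,(\alpha_s^\vee)^{-1}u
\end{equation}
for certain constants $g_{j,s}$. Here $\alpha_s^\vee$ is invertible on $V$, because $\alpha_s^\vee\notin\n$.

Let $\eu'=\sum x'_jy_j+z'$ be the Euler element of $H'$. Write $V_\sigma$ for its weight spaces, and put $V_{\le K}=\bigoplus_{\sigma\le K}V_\sigma$. The weights belong to the discrete set
\[
\Sigma=\{\text{eigenvalues of $z'$ on $\C W'$}\}+\Z_{\ge0}\ \subset\ \mathbb R .
\]
We will compare $\eu'$ with the \emph{transversal Euler operator} on $L_k$,
\[
E=\sum_jx_jy_j+z'=E^0+\beta-\beta^*,\qquad \beta=\sum_j\theta_ja_j^*=-\theta_0a_0^* .
\]
Here $E^0$ is self-adjoint of Hodge degree $0$. The operator $E$ itself is self-adjoint for $Q$.

\subsection{First estimates}
On $L_k$ put $\|v\|_+^2=\|v\|^2+\sum_j\|y_jv\|^2$, and let $\|\cdot\|_-$ be the dual norm. Write $L_k^\pm$ for $L_k$ with these norms.

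\begin{conv}\label{unif}
The integer $k$ is sufficiently large. The word ``bounded'', the constants $C$ and the symbols $O(\cdot)$ refer to estimates that are uniform in $k$ and in the vectors involved. They may depend on $K$. They depend on $b$ only through lower bounds for $|\alpha_s(b)|$ and for the angle between $\n$ and $s\n$, for $s\in S''$. So they are locally uniform in $b$.
\end{conv}

\begin{lem}\label{basic}
\vi On $L_k$, both $\sum_iy_i^*y_i$ and $\sum_ia_i^*a_i$ equal $k+O(1)$. The operators $a_j,x_j,y_j,\beta$ and their adjoints are bounded from $\|\cdot\|_+$ to $\|\cdot\|$, and from $\|\cdot\|$ to $\|\cdot\|_-$. Functions of $D$ are bounded in all three norms.

\vii $\|\theta_0^*v\|\le Ck^{-1/2}\|v\|_+$.

\viii For $s\in S''$, one has $|(su,v)|\le Ck^{-1/2}\|u\|_+\|v\|_+$.
\end{lem}

\begin{proof}
\vi By Proposition \ref{higgs} and \eqref{rel1}, all commutators $[a_i^*,a_{i'}]$ and $[y_i,y_{i'}^*]$ are bounded. Also, $\|v\|_+^2$ is comparable to $\|v\|^2+\sum\|a_j^*v\|^2$, and $\beta^*=\sum\theta_j^*a_j$. The claims follow from these facts and \eqref{rel2}.

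\vii We have $a_j\theta_0^*v=\theta_0^*a_jv$ and $a_0\theta_0^*v=-\beta^*v$. So $(k-C)\|\theta_0^*v\|^2\le\sum_i\|a_i\theta_0^*v\|^2\le C\|v\|_+^2$.

\viii By (i), $k(su,v)=(y_0su,y_0v)+O(\sqrt k)\|u\|\,\|v\|_+$. Since $\h=\n+s\n$, we can write $y_0=\nu+s\nu's^{-1}$ with $\nu,\nu'\in\n$. Then
\[
(y_0su,y_0v)=(s\nu'u,y_0v)+(su,y_0\nu^*v)+(su,[\nu^*,y_0]v)=O(\sqrt k)\|u\|_+\|v\|_+ .\qedhere
\]
\end{proof}

\begin{lem}\label{west}
For $u\in V_{\le K}$, one has

\vi $\|u_k\|_+\le C\|u_k\|$ and $\|u_{k-1}\|^2=(k+O(1))\|u_k\|^2$.

\vii $\|((\alpha_s^\vee)^{-1}u)_k\|\le C\|u_k\|$ for $s\in S''$, and $\|(x_j'u)_{k+1}-x_ju_k\|\le Ck^{-1/2}\|u_k\|$.

\viii $\|Eu_k\|\le C\|u_k\|$ and $\|(\eu'u)_k-Eu_k\|\le Ck^{-1/2}\|u_k\|$.
\end{lem}

\begin{proof}
As $[y_j,y_j^*]$ is bounded, any $v\in L_k$ satisfies
\[
\|y_jv\|^2\le\|v\|\,\|y_j^*y_jv\|\le\|v\|\bigl(\|y_j^2v\|+C\|y_jv\|\bigr).
\]
By induction on $m$, the equation $y_j^mv=0$ implies $\|y_jv\|\le mC\|v\|$. This gives the first estimate in (i). The second follows from $u_{k-1}=y_0u_k$ and Lemma \ref{basic}(i).

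On $V_{\le K}$, the operator $(\alpha_s^\vee)^{-1}$ is a polynomial in the $y_j$. So (i) and \eqref{xprime} imply (ii). To get (iii), apply (i) and (ii) to the vectors $y_ju$.
\end{proof}

By (i), the map $u\mapsto u_k$ is injective on $V_{\le K}$. We denote its image by $V_{\le K}(k)\subset L_k$, and the orthogonal projection onto it by $P=P_{K,k}$.

\section{The transversal Euler operator}\label{s4}

Lemma \ref{west} says that $V_{\le K}(k)$ consists of approximate generalized eigenvectors of $E$. In this section we show that there are no others.

\subsection{The resolvent}
Although $E$ is not normal, the commutation relations control its resolvent $R(\sigma)=(E-\sigma)^{-1}$.

\begin{prop}\label{resolvent}
For $\sigma$ in a compact subset of $\C\smallsetminus\Sigma$, the resolvent exists and $R(\sigma):L_k^-\to L_k^+$ is bounded.
\end{prop}

\begin{proof}
Since $x_j=y_j^*+2\theta_j$, we have $\re(Ev,v)\ge\frac12\|v\|_+^2-C\|v\|^2$. This proves the claim when $\re\sigma\le-C$. It remains to pass from $\sigma-1$ to $\sigma$.

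In $H'$ one has $y_j\eu'=(\eu'+1)y_j$. The same computation in $H_c(W,\h)$ gives $y_jE=(E+1)y_j+\sum_l\kappa''_{jl}y_l$. So $(E-\sigma)v=f$ implies
\[
(E-\sigma+1)\,y_jv=y_jf-\sum_l\kappa''_{jl}y_lv .
\]
The bound for $R(\sigma-1)$ and Lemma \ref{basic} give
\[
\sum_j\|y_jv\|_+\le C\|f\|+Ck^{-1/2}\sum_l\|y_lv\|_+ .
\]
Hence $\sum\|y_jv\|_+\le C\|f\|$. Now $(z'-\sigma)v=f-\sum x_jy_jv$ yields $\|v\|\le C\|f\|$. Thus $R(\sigma)$ exists and is bounded on $L_k$. Finally, fix $\sigma_0\ll0$ and put $R_0=R(\sigma_0)$. The identity
\[
R(\sigma)=R_0+(\sigma-\sigma_0)R_0^2+(\sigma-\sigma_0)^2R_0R(\sigma)R_0
\]
gives the bound from $L_k^-$ to $L_k^+$.
\end{proof}

\subsection{An index computation}\label{index}
Surround the points of $\Sigma+\Z$ by small disjoint circles. Let $\Pi_\sigma(k)=-\frac1{2\pi\sqrt{-1}}\oint R$ be the spectral projection of $E$ on $L_k$ given by the circle around $\sigma$. It is zero unless $\sigma\in\Sigma$. Let $\Gamma$ be the union of the circles around the points $\sigma\le K$ of $\Sigma$, and let $\Pi$ be the sum of the corresponding projections. It is bounded from $L_k^-$ to $L_k^+$, and self-adjoint for $Q$.

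\begin{prop}\label{complete}
One has $\Pi P=P+O(k^{-1/2})$ and $P\Pi=\Pi+O(k^{-1/2})$.
\end{prop}

\begin{proof}
For $\sigma\in\Gamma$, the operator $(\eu'-\sigma)^{-1}$ on $V_{\le K}$ is a polynomial in $\eu'$ with bounded coefficients. So Lemma \ref{west}(iii) gives
\begin{equation}\label{quasi}
R(\sigma)u_k=((\eu'-\sigma)^{-1}u)_k+O(k^{-1/2})\|u_k\|,\qquad u\in V_{\le K}.
\end{equation}
Integration over $\Gamma$ gives the first claim. The second follows from the first, once we know that $\Pi$ and $P$ have the same rank. We will show that $\im\Pi_\sigma(k)\cong V_\sigma$ as $W'$-modules.

Consider the complex with terms $\mathcal K_k^q=L_{k-q}\otimes\bigwedge^q\n^*$ and differential $d=\sum y_j\otimes\epsilon_j$. Put $\partial=\sum x_j\otimes\iota_j$. Here $\epsilon_j$ and $\iota_j$ are exterior multiplication and contraction. A reflection $s\in W'$ acts on $\bigwedge\n^*$ by $1-\frac{1-\lambda_s}2\epsilon(\alpha_s)\iota(\alpha_s^\vee)$. Therefore
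\begin{equation}\label{box}
d\partial+\partial d=\sum_jx_jy_j+\sum_{j,l}\kappa_{jl}\otimes\epsilon_j\iota_l
=E+q-z'_\Delta+\sum_{j,l}\kappa''_{jl}\otimes\epsilon_j\iota_l ,
\end{equation}
where $z'_\Delta$ is $z'$ acting diagonally.

Restrict to the isotypic component of an irreducible $W'$-module $\pi$, on which $z'_\Delta$ is a scalar $z_\pi$. Take the spectral projection of \eqref{box} for the small circle around $\sigma-z_\pi$. Its image is a subcomplex. Since \eqref{box} is null-homotopic, this subcomplex is acyclic if $\sigma\ne z_\pi$, and carries all the cohomology if $\sigma=z_\pi$.

By Lemma \ref{basic}(iii), the last term of \eqref{box} is $O(k^{-1/2})$ from $\|\cdot\|_+$ to $\|\cdot\|_-$. By Proposition \ref{resolvent}, omitting it changes the spectral projection by $O(k^{-1/2})$, and so does not change its rank. Taking Euler characteristics, we find
\begin{equation}\label{recursion}
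\sum_q(-1)^q\Bigl[\im\Pi_{\sigma-q}(k-q)\otimes\textstyle\bigwedge^q\n^*:\pi\Bigr]=\delta_{\sigma,z_\pi}\,[\chi(\mathcal K_k):\pi].
\end{equation}
For the complex $V\otimes\bigwedge\n^*$, formula \eqref{box} holds with $\eu'$ in place of $E$ and without the last term. So the spaces $V_\sigma$ satisfy \eqref{recursion}, with $\chi(V\otimes\bigwedge\n^*)$ on the right.

The two Euler characteristics agree. Indeed, the Koszul homology $\mathcal H$ of $L$ with respect to $x_1,\dots,x_r$ is a finitely generated graded $\C[x_0]$-module. The cohomology of $\mathcal K_k$ is antidual to its component of degree $k$. As $x_0-1$ is injective on graded modules, the cohomology of $V\otimes\bigwedge\n^*$ is antidual to $\mathcal H/(x_0-1)\mathcal H$. These spaces are isomorphic for large $k$. Neither Euler characteristic depends on $b$, so the equality holds uniformly in $b$.

The claim now follows from \eqref{recursion}, by induction on $\sigma$.
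\end{proof}

\begin{cor}\label{coerce}
\vi The restriction of $Q$ to $V_{\le K}(k)$ has bounded inverse.

\vii Let $K_0$ be the largest eigenvalue of $z'$, and fix $n\ge0$. For all $w\in L_k$,
\[
\dist\bigl(w,V_{\le K_0+n}(k)\bigr)\le C\sum_{|I|=n}\|y^Iw\|,\qquad y^I=y_1^{I_1}\cdots y_r^{I_r}.
\]
\end{cor}

\begin{proof}
\vi For $v\in V_{\le K}(k)$, Proposition \ref{complete} gives $Q(v,P\Pi\J v)=(1+O(k^{-1/2}))\|v\|^2$.

\vii It suffices to prove, for $K\ge K_0$, that
\[
\dist(w,V_{\le K}(k))\le C\Delta,\qquad\Delta:=\sum_j\dist(y_jw,V_{\le K-1}(k-1)).
\]
Both sides depend only on $w$ modulo $V_{\le K}(k)$, so assume $Pw=0$. The operator
\[
Z=\frac1{2\pi\sqrt{-1}}\oint_\Gamma R(\sigma)(\sigma-z')^{-1}d\sigma
\]
is bounded from $L_k^-$ to $L_k^+$. It satisfies $Z\Pi=0$ and $Z(E-z')=1-\Pi$. Thus $(1-\Pi)w=\sum Zx_jy_jw$.

By Lemma \ref{west}(ii) and Proposition \ref{complete}, the map $Zx_j$ is $O(k^{-1/2})$ on $V_{\le K-1}(k-1)$. Hence
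\[
\|(1-\Pi)w\|_+\le C\Delta+Ck^{-1/2}\|w\|_+ .
\]
On the other hand, $w=P^\perp(1-\Pi)w+O(k^{-1/2})\|w\|$ and $\|\Pi w\|_+\le C\|w\|$. So $\|w\|_+\le C\|(1-\Pi)w\|_+$, and the claim follows.
\end{proof}

\section{Asymptotics of Whittaker vectors}\label{s5}

In this section we show that $V_{\le K}(k)$ approaches a Hodge substructure of $L_k$.

\subsection{Evolution equations}
For large $k$, choose $\gamma_k>0$ with $\gamma_k=(k+h)\gamma_{k-1}$. On the fixed space $V_{\le K}$ we have the forms
\[
Q_k(u,v)=\gamma_kQ(u_k,v_k),\qquad (u,v)_k=\gamma_k(u_k,v_k).
\]
Operators on $V_{\le K}$ are measured in the norm $\|\cdot\|_k$. Given an operator $A$ on $L_k$, we write $\bar A=\bar A_k$ for $PAP$, regarded as an operator on $V_{\le K}$. By Lemma \ref{west}, the operator $\eu'=\bar E+O(k^{-1/2})$ is bounded. So are its spectral projections, since they are polynomials in $\eu'$. Put
\[
\varepsilon_k=\|P^\perp DP\|_2 .
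\]

\begin{lem}\label{evol}
Up to errors $O(k^{-3/2})\|u\|_k\|v\|_k$, one has
\begin{align}
Q_{k-1}(u,v)&=Q_k(u,v)-k^{-1}Q_k(\eu'u,v),\label{evQ}\\
(u,v)_{k-1}&=(u,v)_k-k^{-1}((\eu'-2\bar\beta)u,v)_k .\label{evh}
\end{align}
Moreover, $\varepsilon_{k-1}^2=\varepsilon_k^2+O(k^{-1})$ and
\begin{equation}\label{evD}
\bar D_{k-1}=\bar D_k+k^{-1}\bigl(\bar\beta^*+O(\varepsilon_k+k^{-1})\bigr).
\end{equation}
\end{lem}

\begin{proof}
Recall that $u_{k-1}=y_0u_k$. On $L_k$ we have the identities
\begin{gather*}
x_0y_0=k+h-E-z'',\qquad y_0^*y_0=x_0y_0+2\beta+2\theta_0\theta_0^*,\\
y_0^*Dy_0=y_0^*y_0D+\beta^*+\theta_0\theta_0^* .
\end{gather*}
The first two give \eqref{evQ} and \eqref{evh}. The terms $z''$ and $\theta_0\theta_0^*$ go into the error, by Lemma \ref{basic}(ii),(iii).

In the third identity, write $Du_k=(\bar D_ku)_k+P^\perp Du_k$. The operator $y_0^*y_0-k$ is bounded on $V_{\le K}(k)$, so $(P^\perp Du_k,y_0^*y_0v_k)=O(\varepsilon_k)\|u_k\|\|v_k\|$. This gives \eqref{evD}.

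Similarly, $y_0^*D^2y_0=y_0^*y_0D^2+(\beta^*+\theta_0\theta_0^*)(2D+1)$ shows that $\overline{D^2}$ changes by $O(k^{-1})$ at each step. It remains to note that $\varepsilon_k^2=\Tr(\overline{D^2}-\bar D^2)$.
\end{proof}

\subsection{A monotonicity formula}

\begin{prop}\label{graded}
One has $\sum_k\varepsilon_k^2/k\le C$ and $\varepsilon_k\to0$.
\end{prop}

\begin{proof}
Put $t_K(k)=\re\Tr(P_{K,k}\beta)$. By \eqref{evQ}, \eqref{evh} and Corollary \ref{coerce}(i), the quantity
\[
\log\bigl(|\det Q_k|/\det(\,,)_k\bigr)
\]
increases by $2t_K(k)/k+O(k^{-3/2})$ from $k-1$ to $k$. The same corollary says that this quantity is bounded. So the partial sums of $\sum t_K(k)/k$ are bounded, for each $K$.

Put $P_-=P_{K-1,k-1}$ and
\[
\delta_k^2=k^{-1}+\sum_j\bigl(\|P_-^\perp x_j^*P\|_2^2+\|P^\perp y_j^*P_-\|_2^2\bigr).
\]
We have $P_-^\perp y_jP=0$, and $P^\perp x_jP_-=O(k^{-1/2})$ by Lemma \ref{west}(ii). So Lemma \ref{squares} gives
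\[
\delta_k^2=4t_K(k)-4t_{K-1}(k-1)+O(k^{-1}),
\]
and therefore $\sum\delta_k^2/k\le C$.

We claim that $\varepsilon_k\le C\delta_k$. We may assume that $\delta_k$ is small. Up to $O(\delta_k)$, the operators $a_j^*,\theta_j^*$ send $\im P$ into $\im P_-$, and $a_j,\theta_j$ send $\im P_-$ into $\im P$. For $|\zeta|=1$, put
\begin{align*}
E_\zeta&=\zeta^DE\zeta^{-D}=\sum_j(a_j+\zeta^{-1}\theta_j)(a_j^*-\zeta\theta_j^*)+z',\\
X_\zeta&=\sum_jP(a_j+\zeta^{-1}\theta_j)P_-(a_j^*-\zeta\theta_j^*)+z'\ \in\ \operatorname{End}(\im P).
\end{align*}
Then $\|E_\zeta v-X_\zeta v\|_-\le C\delta_k\|v\|$ for $v\in\im P$. Proposition \ref{resolvent} applies to $E_\zeta$ as well. So, for $\sigma\in\Gamma$,
\[
v=(E_\zeta-\sigma)^{-1}(X_\zeta-\sigma)v+O(\delta_k)\|v\| .
\]
Hence $X_\zeta-\sigma$ has bounded inverse, and this inverse agrees with $(E_\zeta-\sigma)^{-1}$ on $\im P$ up to $O(\delta_k)$.

The spectrum of $X_1=\bar E$ lies inside $\Gamma$. By continuity in $\zeta$, so does that of every $X_\zeta$. Integration over $\Gamma$ now gives $\zeta^D\Pi\zeta^{-D}P=P+O(\delta_k)$. By Proposition \ref{complete}, it follows that $P^\perp\zeta^{-D}P=O(\delta_k)$. Since $D$ is a linear combination of finitely many of the operators $\zeta^{-D}$, the claim is proved.

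Thus $\sum\varepsilon_k^2/k\le C$. As $\varepsilon_k^2$ changes by $O(k^{-1})$ at each step, it tends to zero.
\end{proof}

\subsection{Growth of norms}

\begin{prop}\label{growth}
For every $\eta>0$ there is a constant $C_\eta$ such that, for $u\in V_\sigma$ and $k\ge k'$,
\[
C_\eta^{-1}(k/k')^{\sigma-\eta}\|u\|_{k'}^2\le\|u\|_k^2\le C_\eta(k/k')^{\sigma+\eta}\|u\|_{k'}^2 .
\]
\end{prop}

\begin{proof}
Take $K\ge\sigma$. The operators $E^0,\beta,\beta^*$ are bounded on $\im P$. If $A$ is one of them, then $[\bar D,\bar A]=\overline{[D,A]}+O(\varepsilon_k)$. Commutators have trace zero, so the traces of $\bar\beta^*\bar E^0$ and $\bar\beta^*\bar\beta^*$ are $O(\varepsilon_k)$. By \eqref{evD},
\[
\Tr(\bar D_{k-1}\eu')-\Tr(\bar D_k\eu')=k^{-1}\bigl(\|\bar\beta\|_2^2+O(\varepsilon_k+k^{-1/2})\bigr).
\]
The traces on the left are bounded. Put $\rho_k=\|\bar\beta_k\|_2+k^{-1/2}$ and $T=\log(k/k')$. Proposition \ref{graded} and the Cauchy--Schwarz inequality give
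\begin{equation}\label{mean}
\sum_{k'<n\le k}\rho_n^2/n\le C(1+\sqrt T).
\end{equation}

Now $\eu'=\bar E^0+O(\rho_k)$, and $(\eu'-\sigma)^mu=0$ for a fixed $m$. As $\bar E^0$ is self-adjoint, this implies $\|(\bar E^0-\sigma)u\|_k\le C\rho_k^{1/m}\|u\|_k$. By \eqref{evh},
\[
\log\|u\|_k^2-\log\|u\|_{k-1}^2=k^{-1}\bigl(\sigma+O(\rho_k^{1/m})\bigr).
\]
Sum this from $k'$ to $k$. For any $\eta'>0$ we have $\rho^{1/m}\le\eta'+C_{\eta'}\rho^2$. So, by \eqref{mean}, the total error is at most $\eta T$ plus a constant depending on $\eta$.
\end{proof}

\subsection{The Hodge filtration}
Put $G^p=\bigoplus_{q\ge p}L^q$ and
\[
G^pV=\{u\in V\mid u_k\in G^p\text{ for all }k\}.
\]
The operators $y_i$ preserve $G^p$.

Since $\varepsilon_k\to0$, there are Hodge-graded subspaces $A_K(k)=\bigoplus_pA^p_K(k)$ of $L_k$ whose orthogonal projections are $P_{K,k}+o(1)$. By \eqref{evD}, the eigenvalues of $\bar D_k$ change by $o(1)$ at each step. So $d_K^p=\dim A_K^p(k)$ is independent of $k\gg0$.

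\begin{prop}\label{strict}
One has $\dim(G^pV\cap V_{\le K})=\sum_{q\ge p}d_K^q$.
\end{prop}

\begin{proof}
The subspaces $\{u\in V_{\le K}\mid u_k\in G^p\}$ decrease with $k$, so they stabilize. The inequality $\le$ is then clear. We must show that $\dim(G^p\cap V_{\le K}(k'))\ge\sum_{q\ge p}d_K^q$ for each large $k'$.

For $k=Rk'$ with $R\ge2$, consider the map
\[
U=(\gamma_{k'}/\gamma_k)^{1/2}\,y_0^{k-k'}:\ L_k\to L_{k'} .
\]
It preserves $G^p$, and sends $\gamma_k^{1/2}u_k$ to $\gamma_{k'}^{1/2}u_{k'}$ for $u\in V$. Choose $C_0$ such that $\sum y_i^*y_i\le t+h+C_0$ on $L_t$ for all $t$. The $y_i$ commute, so iterating this bound gives
\[
\sum_{|J|=m}\frac{m!}{J!}\,\|y_0^{J_0}\cdots y_r^{J_r}v\|^2\le\prod_{t=k-m+1}^k(t+h+C_0)\ \|v\|^2,\qquad v\in L_k .
\]
Keep only the term $J=(k-k',I)$, where $|I|=n$. We obtain $\|y^IU\|^2\le C_nR^{C_0-n}$. In particular, $\|U\|^2\le CR^{C_0}$.

Choose $K<\mu_-<\mu_+$ such that $(K,\mu_+]$ does not meet $\Sigma$. Choose $n\ge C_0+\mu_+$ with $K':=K_0+n\ge K$. We then have three estimates.
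\begin{enumerate}
\item On $V_{\le K}(k)$, one has $\|Uv\|\ge C^{-1}R^{-\mu_-/2}\|v\|$.
\item On $V_{\le K'}(k)/V_{\le K}(k)$, the induced map has norm at most $CR^{-\mu_+/2}$.
\item On $L_k/V_{\le K'}(k)$, the induced map has norm at most $CR^{-\mu_+/2}$.
\end{enumerate}
The first two follow from Proposition \ref{growth}, since the spectral projections of $\eu'$ are bounded. The third follows from Corollary \ref{coerce}(ii) and the bound on $y^IU$.

For $R=2^m$, the map induced on $L_k/V_{\le K}(k)$ is a product of $m$ bounded block triangular maps. By (2) and (3), its norm is at most $CmR^{-\mu_+/2}$. Fix $m$ so large that this is at most a quarter of the lower bound in (1).

For $v\in L_k$, put $\angle(v)=\dist(v,V_{\le K}(k))/\|v\|$. As $\|U\|$ is bounded for this fixed $R$, there is $\epsilon>0$ such that
\[
\angle(v)\le\epsilon\quad\Longrightarrow\quad Uv\ne0\ \text{ and }\ \angle(Uv)\le\tfrac12\angle(v).
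\]
For large $t$, every nonzero vector of $G^p\cap A_K(R^tk')$ has $\angle\le\epsilon$. Apply $t$ successive maps $U$ to this space. We get a subspace of $G^p\cap L_{k'}$, of dimension $\sum_{q\ge p}d_K^q$, on which $\angle\le2^{-t}\epsilon$. Any limit of these subspaces, as $t\to\infty$, lies in $G^p\cap V_{\le K}(k')$.
\end{proof}

\section{Proofs of the main results}\label{s6}

\subsection{Proof of Theorem \ref{limit}}
Let $\G^pV_\sigma$ be the projection of $G^pV\cap V_{\le\sigma}$ to $V_\sigma$ along $V_{<\sigma}$. The group $W'$ and the $y_j$ preserve $G^pV$. By \eqref{xprime}, we have $x_j'G^pV\subset G^{p-1}V$. These operators are homogeneous, so $\G$ has the same properties.

For $u,v\in V_\sigma$, consider the sequence $Q_k(k^{-\eu'}u,v)$. By \eqref{evQ} and Proposition \ref{growth}, its increments are $O(k^{-3/2+\eta})$ for every $\eta>0$. So it converges to a limit $Q_\infty(u,v)$, with error $O(k^{-1/2+\eta})$. Using Proposition \ref{growth} again, we get
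\begin{equation}\label{model}
Q_k(u,v)=k^\sigma Q_\infty(e^{N\log k}u,v)+O(k^{-1/4})\|u\|_k\|v\|_k .
\end{equation}
We declare distinct weight spaces to be $Q_\infty$-orthogonal.

By Lemma \ref{west}(iii), the operator $\eu'$ is self-adjoint for $Q_k$ up to $O(k^{-1/2})$. So $Q_\infty$ is Hermitian and $N$ is self-adjoint for it. For $u\in V_\sigma$ and $v\in V_{\sigma+1}$, Lemma \ref{west}(ii) gives
\[
Q_{k+1}(x_j'u,v)=(k+1+h)\,Q_k(u,y_jv)+O(k^{\sigma+1/2+\eta}).
\]
Replace $u$ by $k^{-\eu'-1}u$ and let $k\to\infty$. We get $Q_\infty(x'_ju,v)=Q_\infty(u,y_jv)$. The form $Q_\infty$ is clearly $W'$-invariant, so it is contravariant.

It remains to prove positivity. We have $\Pi^*=\J\Pi\J$, and $[\J,P]\to0$ by Proposition \ref{graded}. With Proposition \ref{complete}, this gives $\Pi P^\perp\to0$, and so $\Pi-P\to0$. By \eqref{quasi}, the projection $V_{\le\sigma}(k)\to V_\sigma(k)$ is therefore within $o(1)$ of the orthogonal projection onto the complement of $V_{<\sigma}(k)$. Hence $V_\sigma(k)$ is within $o(1)$ of a Hodge-graded subspace $\bigoplus_pB^p(k)$ of $L_k$.

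Apply Proposition \ref{strict} to $V_{\le\sigma}$. It shows that the image of $\G^pV_\sigma$ in $L_k$ contains a subspace within $o(1)$ of $\bigoplus_{q\ge p}B^q(k)$. Applied to $V_{<\sigma}$ as well, it shows that the two spaces have the same dimension.

Thus, in a suitable $(\,,)_k$-orthonormal basis of $V_\sigma$, the pair $(\G,Q_k)$ converges to a filtration and a form which polarizes it. Being polarized is an open condition. By \eqref{model}, the form $Q_\infty(e^{\tau N}\cdot,\cdot)$ polarizes $\G$ for $\tau=\log k$ and all large $k$. The set of $\tau$ with this property is semialgebraic, so it contains all large real numbers. \qed

\subsection{Proof of Theorem \ref{main}(i)}\label{pure}
We use the following form of Schmid's theorem on nilpotent orbits \cite[Theorem 6.16]{Sch}; see also \cite[\S3]{CKS}.

\begin{thm}[Schmid]\label{schmid}
Let $A$ be a finite dimensional space with a Hermitian form $Q$, a filtration $\G$, and a nilpotent self-adjoint operator $N$ such that $N\G^p\subset\G^{p-1}$. Suppose that $Q(e^{\tau N}\cdot,\cdot)$ polarizes $\G$ for $\tau\gg0$. Then, for $m\ge0$, the induced filtration on the primitive part $\ker N^{m+1}\subset\gr^\M_mA$ is polarized by $Q(N^m\cdot,\cdot)$, up to a sign depending only on $m$.
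\end{thm}

To obtain this from the statement for real Hodge structures, pass to $A\oplus\bar A$. The operator $-\sqrt{-1}N$ is an infinitesimal isometry of $Q$, and the hypothesis says that it defines a nilpotent orbit through $\G$.

On $V_\sigma$ we have $N=\sum x_j'y_j+z'-\sigma$, so $N\G^p\subset\G^{p-1}$. Hence Theorem \ref{schmid} applies to each weight space of $V$. The primitive part $\mathcal P_m\subset\gr_m^\M V$ is an $H'$-module on which $\eu'$ is semisimple. The form $\pm Q_\infty(N^m\cdot,\cdot)$ on it is contravariant, and polarizes $\G$ on every weight space.

The $y_j$ preserve $\G^{p+1}$, so the $x_j'$ preserve $(\G^{p+1})^\perp$. Also, $x_j'\G^p\subset\G^{p-1}$. So $x_j'$ has components of Hodge degrees $0$ and $-1$ only, and $\mathcal P_m$ is a Hodge module. By Proposition \ref{hodge}(i), it is semisimple.

Each $\gr_m^\M V$ is a direct sum of modules isomorphic to primitive parts, so it is semisimple. Taking the contragredient exchanges $\gr_m^\M$ and $\gr_{-m}^\M$, and the factor $\C[\n^{W'}]$ plays no role. This proves the claim for $\Res_bL$. \qed

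\subsection{Proof of Theorem \ref{main}(ii)}
We now let $b$ vary. The completion of $L$ along $Y$ is $\prod_\sigma\EE_\sigma$, where the weight spaces $\EE_\sigma$ are vector bundles on $Y$. The operators \eqref{yprime}, for $y\in\h^{W'}$, give them flat connections $\nabla$ with regular singularities \cite[\S3.7]{BE}. By \cite[\S8]{BG}, we have $\Sp_YL=\bigoplus_\sigma\EE_\sigma$.

Let $V^0\subset V$ be the subspace killed by $\n^{W'}$. It is the graded antidual of the fiber of $\Sp_YL$ at $b$. We have $V=V^0\otimes\C[\n^{W'}]$. For $\nu\in\n^{W'}$, the derivative in the direction $\nu$ of the flat section through $u\in V^0$ is $x'_\nu u$, where $x_\nu=\nu^\dagger$.

\medskip\noindent\emph{The form is flat.}
Let $b_t$ be a path of unit vectors in $Y$, avoiding the coroot lines, with $\nu=\dot b_t\perp b_t$. Let $u,v$ be flat sections of $V^0_\sigma$ along it. Then
\[
\tfrac d{dt}Q_k(u,v)=Q_k(x'_\nu u,v)+Q_k(u,x'_\nu v).
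\]
We have $Q(x_\nu u_{k-1},v_k)=0$, because $\nu v=0$. By \eqref{xprime}, Lemma \ref{basic}(iii) and Lemma \ref{west}(ii), the derivative is therefore $O(k^{-1/2})\|u\|_k\|v\|_k$. By Proposition \ref{growth} and Convention \ref{unif}, this is $O(k^{\sigma-1/4})$, locally uniformly in $t$. So $Q_\infty(u,v)$ is constant.

Since $\dim Y\ge2$, any two nearby points of the unit sphere are joined by a short path of this kind. Thus $Q_\infty|_{V^0}$ is flat on the unit sphere of $Y$, away from the coroot lines. We extend it radially by parallel transport.

\medskip\noindent\emph{The filtration is algebraic.}
The space $F_p=\bigoplus_{q\le p}L^q$ is a $\C[\h]$-submodule of $L$, whose annihilator in $V$ is $G^{p+1}V$. Let $\mathcal F_{p,\sigma}$ be the subsheaf of $\bigoplus_{\sigma'\le\sigma}\EE_{\sigma'}$ generated by its image, and put $F_p\EE_\sigma=\mathcal F_{p,\sigma}\cap\EE_\sigma$. By \eqref{yprime}, we have $\nabla F_p\EE_\sigma\subset\Omega^1_Y\otimes F_{p+1}\EE_\sigma$.

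Fix $K$. Consider these subsheaves for $\sigma\le K$, together with those that they induce on the primitive parts of $\gr^\M\EE_\sigma$. On some dense conic open set $Y^\circ\subset Y$, they are subbundles and their formation commutes with taking fibers. We also remove the coroot lines from $Y^\circ$.

Let $b\in Y^\circ$ be a unit vector. Near $b$, choose frames of the annihilators of the $\mathcal F_{p,\sigma}$, each extending the previous one. Take their derivatives of all orders at $b$, along the hyperplane $x_0=1$. These derivatives lie in $G^{p+1}V$, their span contains $G^{p+1}V\cap V_{\le K}$, and their components of top weight are linearly independent. Hence, for $\sigma\le K$,
\[
\G^{p+1}V_\sigma=\bigoplus_{n\ge0}\bigl(F_p\EE_{\sigma-n}|_b\bigr)^\perp\otimes\C[\n^{W'}]_n .
\]
The decomposition of $V_\sigma$ by polynomial degree $n$ is $N$-stable and $Q_\infty$-orthogonal. So the summand $V^0_\sigma$, filtered by the annihilators of the $F_p\EE_\sigma|_b$, satisfies the hypothesis of Theorem \ref{schmid}.

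\medskip\noindent\emph{Conclusion.}
Dualizing, we see that each primitive part of $\gr^\M\EE_\sigma$ has a flat Hermitian form which polarizes its filtration at all unit vectors of $Y^\circ$. The operator $\eu$ preserves $F_p$. It acts on $\gr^\M\EE_\sigma$ as the covariant derivative along the Euler vector field, plus $\sigma$. So the filtration is radially flat, and it is polarized on all of $Y^\circ$.

Thus $\gr_m^\M\EE_\sigma$ underlies a polarized complex variation of Hodge structure on $Y^\circ$. On a smooth quasi-projective variety such a local system is semisimple, and its irreducible summands underlie variations of the same kind; see \cite[\S1]{De} and \cite[Part 5]{Mo}. Since $\pi_1(Y^\circ)\to\pi_1(Y)$ is onto, it is semisimple on $Y$.

By part (i), we can write $\gr_m^\M\Sp_YL=\bigoplus_{L'}\mathbb V_{L'}\otimes L'$, with $L'$ simple. Each $\mathbb V_{L'}$ is a direct summand of $\gr_m^\M\EE_\sigma$, where $\sigma$ is the lowest weight of $L'$. Taking $K\ge K_0$ completes the proof. \qed

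\subsection{Proof of Corollary \ref{loewy}}
The layers $\gr^\M_m$ vanish unless $|m|\le d-1$. By Theorem \ref{main}(i), the Loewy length of $\Res_bL$ is at most $2d-1$.

Category $\OO$ for $(W',\h')$ is the category of modules over a basic quasi-hereditary algebra $A$ \cite{GGOR}. The endomorphism $N$ is given by a central nilpotent element of $A$. Simple $A$-modules have no self-extensions, so $e\,(\operatorname{rad}A)\,e\subset\operatorname{rad}^2A$ for every primitive idempotent $e$. Hence $N\in\operatorname{rad}^2A$. As $N^{d-1}\neq0$ on $\Res_bL$, the Loewy length is at least $2d-1$.

If $d=1$, then both modules in the statement are semisimple by Theorem \ref{main}. Conversely, $N$ preserves every submodule, so it vanishes on a semisimple module. \qed

\end{document}
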